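# Noether's Problem for the Alternating Groups in Characteristic Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over every field of characteristic $2$ and for every $n$, the rational functions in $n$ variables which are invariant under the alternating group $A_n$ form a purely transcendental extension. It follows that $A_n$ has a generic polynomial over $\mathbb F_2$, and that the Grunwald problem for $A_n$ is solvable over all global fields of characteristic $2$. The proof rests on a formula for the Berlekamp discriminant on rank two modules of polynomials over $k[x^4]$.

**Contents.** §0. Introduction. §1. Background. §2. Rank Two Bundles of Polynomials. §3. The Generic Bundle. §4. Linearising the Discriminant.

## §0. Introduction

The subject of this paper is the following problem of Noether (cf. [No]).

**Problem I.** Let $k$ be a field, and let a subgroup $G\subseteq S_n$ permute the variables $x_1,\dots,x_n$. Is the field $k(x_1,\dots,x_n)^G$ rational, that is, purely transcendental over $k$?

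Her aim was to parametrise all equations with group $G$. A positive answer to Problem I gives a positive answer to the following.

**Problem II.** Does $G$ have a generic polynomial over $k$? This means a polynomial with Galois group $G$ over a rational function field $k(t_1,\dots,t_r)$ whose specialisations yield every Galois extension with group $G$ of every infinite field containing $k$.

Problem I has a positive answer for $S_n$, and for $p$-groups in characteristic $p$ (cf. [Ku]). It has a negative answer for some cyclic groups over $\mathbb Q$ (cf. [Sw]), and for some $p$-groups over $\mathbb C$ (cf. [Sa1]).

For the alternating groups the answer is positive when $n\le5$, the case $n=5$ being due to Maeda (cf. [Ma]). In characteristic $2$, the isomorphism $A_8\simeq \mathrm{GL}_4(\mathbb F_2)$ and Dickson's invariants give stable rationality for $n=8$ (cf. [Di]).

For general $n$ there are several partial results. Over $\mathbb Q$, Plans reduced the case of an odd $n$ to that of $n-1$ (cf. [Pl]). Bogomolov and Petrov showed that unramified cohomology gives no obstruction over $\mathbb C$ (cf. [Bo-Pe]). Merkurjev proved retract rationality one prime at a time (cf. [Mer]). We know of no field over which either problem had been solved for infinitely many alternating groups. We solve both, for all $n$, in characteristic $2$.

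**Theorem A.** *Let $k$ be a field of characteristic $2$. For every $n\ge1$, the field $k(x_1,\dots,x_n)^{A_n}$ is rational over $k$.*

The quadratic extension of the field of symmetric functions defined by $A_n$ is an Artin–Schreier extension, whose class is the Berlekamp discriminant (cf. 1.1). We show that this class is represented by a coordinate.

**Theorem B** (cf. Propositions 4.1.1 and 4.2.1). *Let $k$ be a field of characteristic $2$, and $n\ge2$. There exist an intermediate field $k\subseteq M\subset k(x_1,\dots,x_n)^{S_n}$, and an element $t$ transcendental over $M$, such that*
$$k(x_1,\dots,x_n)^{S_n}=M(t),\qquad k(x_1,\dots,x_n)^{A_n}=M(y),\qquad y^2+y=t.$$

The two invariant fields are therefore isomorphic over $M$. The first is rational over $k$, so Theorem A follows. By the standard arguments of [Sa] we also obtain the following (cf. 4.3).

**Theorem C.** *(i) The group $A_n$ has a generic polynomial over $\mathbb F_2$, of degree $n$ and with $n$ parameters.*

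*(ii) Let $K$ be a global field of characteristic $2$, and $S$ a finite set of places. Any collection of $A_n$-torsors over the completions $K_w$, $w\in S$, is induced by a Galois field extension of $K$ with group $A_n$.*

We now describe the method. The ring $k[x]$ is free of rank $4$ over $k[x^4]$. A submodule $\Lambda$ of rank two has a Wronskian, whose zeros we call critical points. As a polynomial $f$ varies in $\Lambda$, its Berlekamp discriminant varies by a sum of local terms, one for each critical point. Each term is a fractional linear function of the $3$-jet of $f$ at that point (cf. Theorem 2.2.1).

Given a generic $f$ of degree $n$, we choose $\Lambda$ containing $f$ with as few critical points as possible. There are then about $n/3$ of them, and $\Lambda$ contains just enough polynomials of degree $n$ for the local terms to vary independently.

If $n\equiv2 \bmod 3$, one critical point can be placed at infinity, and its local term gives the coordinate $t$. In the other cases the local terms are only defined over an inseparable extension. We then move $\Lambda$ by the flow
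$$A(x^2)+xB(x^2)\longmapsto A(x^2+t)+xB(x^2+t),$$
and lift this flow to the polynomials $f$ in such a way that the discriminant varies linearly.

Three earlier ideas are related to this method. Mestre constructed pencils of constant discriminant through a general polynomial of odd degree (cf. [Me]). The discriminant simplifies when a polynomial is varied by $p$-th powers, as exploited in [Co-Co-Gr] and [Sa-Sh]. Finally, Sugiyama and Yasuda brought out the special role of fourth powers in the ramification of covers in characteristic $2$ (cf. [Su-Ya]). Our argument uses that the Wronskian is a polynomial in $x^2$, and says nothing about other characteristics.

The paper is arranged as follows. §1 recalls the Berlekamp discriminant and computes it for some local extensions. §2 proves the comparison formula and studies the flow. §3 describes the generic module $\Lambda$, viewed as a vector bundle. §4 contains the proofs of Theorems B and C.

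## §1. Background

All fields in this paper have characteristic $2$.

### 1.1 The Berlekamp discriminant

For a field $K$, put
$$H(K)=K/\{c^2+c: c\in K\}=H^1(K,\mathbb Z/2\mathbb Z).$$
We write $\equiv$ for equality in $H(K)$, so that $c^2\equiv c$. We use the following standard facts.

**(H1)** The map $H(K)\to H(K')$ is bijective if $K'/K$ is purely inseparable, and injective if $K'/K$ is purely transcendental.

**(H2)** The map $H(K)\to H(K((t)))$ is injective, and the elements of $tK[[t]]$ have trivial class.

**(H3)** A class in $H(K(t))$ which, over $\overline K$, is unramified at every point of $\mathbb P^1$ comes from $H(K)$.

For a finite étale $K$-algebra $E$, let $\Phi(E)\in H(K)$ be the sign character of the Galois action on the geometric points of $E$. It is additive in products and commutes with field extensions.

Let $V_n=H^0(\mathbb P^1,\mathcal O(n))$ be the space of polynomials in $x$ of degree at most $n$. We call its elements forms of degree $n$. A form $F$ is *separable* if its divisor on $\mathbb P^1$ is étale. We then write $\Phi(F)$ for the class of this divisor. A simple zero at $\infty$ does not affect $\Phi(F)$.

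If the finite roots of $F$ are $\xi_i$, then $\Phi(F)$ is represented by the Berlekamp discriminant (cf. [Be])
$$\operatorname{Berl}(F)=\sum_{i<j}\frac{\xi_i\xi_j}{(\xi_i+\xi_j)^2}.$$
Indeed, this equals $y^2+y$ for $y=\sum_{i<j}\xi_i/(\xi_i+\xi_j)$, and odd permutations send $y$ to $y+1$. In low degrees,
$$\operatorname{Berl}(x^2+px+q)=\frac q{p^2},\qquad \operatorname{Berl}(x^3+px^2+qx+r)=\frac{p^3r+pqr+q^3+r^2}{(pq+r)^2}.\tag{1}$$

For a non-zero form $f$ of degree $n$ over an extension of $k$, let $k(f)$ be the field generated by the ratios of its coefficients. We call $f$ *generic* if $k(f)$ has transcendence degree $n$ over $k$. Theorem B is equivalent to the following assertion.

**$(\mathrm L_n)$** *If $f$ is generic of degree $n$, then $k(f)=M(t)$, with $M\supseteq k$, $t$ transcendental over $M$, and $\Phi(f)\equiv t$.*

### 1.2 Some local extensions

**Lemma 1.2.1.** *Let $\varphi\in K[[\delta]]$ have order $e\ge1$ and non-zero derivative. View $K((\delta))$ as an extension of $K((t))$ by $t=\varphi(\delta)$, and let $\Phi$ be its class.*

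*(i) If $e$ is odd, then $\Phi$ is trivial over $\overline K((t))$.*

*(ii) If $\varphi=a\delta^2+b\delta^3+\cdots$ with $ab\ne0$, then $\Phi\equiv a^3/(b^2t)+c$ for some $c\in K$.*

*(iii) If $\varphi=a\delta^4+b\delta^5+\cdots$ with $ab\ne0$, then $\Phi\equiv1$.*

*Proof.* In case (i), the extension becomes cyclic of odd degree over $\overline K$.

In the other cases, let $U=a^{-1}+ba^{-2}\delta+\cdots$ be the truncation of $\delta^e/\varphi$ to degree less than $e$. By Weierstrass preparation, the minimal polynomial of $\delta$ is congruent to $\delta^e+tU(\delta)$ modulo $t^2$. Assertion (ii) now follows from (1) and (H2).

In case (iii), write the minimal polynomial as $\delta^4+c_3\delta^3+c_2\delta^2+c_1\delta+c_0$. All the $c_i$ are divisible by $t$, and $c_1$ has valuation $1$. The quartic has the same sign character as its resolvent cubic
$$Y^3+c_2Y^2+c_1c_3Y+(c_1^2+c_0c_3^2).$$
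The three coefficients have valuations $\ge1$, $\ge2$, and exactly $2$. By (1), the Berlekamp discriminant of this cubic lies in $1+tK[[t]]$. $\square$

## §2. Rank Two Bundles of Polynomials

### 2.1 Notations

Let $K$ be a field, and put $u=x^2$, $v=x^4$. Every polynomial is uniquely of the form $F=A(u)+xB(u)$. A prime denotes $d/dx$ and a dot denotes $d/du$, so that $F'=B$. The Wronskian of $F$ and $G=C(u)+xD(u)$ is
$$\operatorname{Wr}(F,G)=F'G+FG'=AD+BC\in K[u].$$
It is alternating and bilinear over $K[v]$.

Let $\pi:\mathbb P^1_x\to\mathbb P^1_v$ be given by $v=x^4$, and put
$$\mathcal E_n=\pi_*\mathcal O(n)=\bigoplus_{i=0}^3\mathcal O\big(\lfloor (n-i)/4\rfloor\big)\,x^i.$$
Thus $H^0(\mathcal E_n(N))=V_{n+4N}$. If $\beta\in\mathbb P^1_x(\overline K)$ has local parameter $\delta$, the fibre of $\mathcal E_n$ at $\pi(\beta)$ is $\mathcal O(n)/\delta^4$. We call it the fibre at $\beta$.

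Let $\Lambda\subset\mathcal E_n$ be a subbundle of rank $2$ and degree $\lambda$. It is determined by its generic fibre, which is a plane in the $K(v)$-vector space $K(x)$. The Wronskian defines a map $\pi^*\det\Lambda\to\mathcal O(2n-2)$. Up to a scalar, this is a form $W=W_\Lambda$ in the variable $u$, of degree
$$m=n-1-2\lambda .$$
The points $\beta\in\mathbb P^1_x(\overline K)$ at which $W$ vanishes are the *critical points* of $\Lambda$.

**Definition 2.1.1.** The bundle $\Lambda$ is *simple* if $W$ is a separable form in $u$, and if the fibre of $\Lambda$ at each critical point has a basis $\psi,\chi$ whose orders of vanishing are exactly $0$ and $2$.

For such a basis,
$$\chi/\psi=a\delta^2+b\delta^3 \pmod{\delta^4},\qquad ab\ne0.\tag{2}$$
Here $b\neq0$ because the Wronskian vanishes to order exactly $2$ in $\delta$.

**Lemma 2.1.2.** *Let $\Lambda$ be simple. A section $F$ of $\Lambda(N)$ is a separable form of degree $n+4N$ if and only if it is non-zero in every fibre, and $F(\beta)\ne0$ at every critical point $\beta$.*

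*Proof.* At a non-critical point, the fibre of $\Lambda$ maps isomorphically onto $\mathcal O(n)/\delta^2$. At a critical point, the elements of the fibre which vanish are the multiples of $\chi$, and they vanish to order at least $2$. $\square$

### 2.2 The comparison formula

Let $\Lambda$ be simple, and let $\beta$ be a critical point, with $\psi,\chi,a,b$ as in (2). If $F$ is a separable section of some $\Lambda(N)$, write its image in the fibre as $s\psi+s'\chi$, and put
$$w_\beta(F)=\frac{a^3}{b^2}\cdot\frac{s'}s .$$
This is unchanged if we rescale $F$, $\psi$ or $\chi$, or change the parameter $\delta$. Replacing $\psi$ by $\psi+c\chi$ adds a constant independent of $F$. Hence
$$w_\beta(F,G)=w_\beta(F)+w_\beta(G)$$
is independent of all choices. Its sum over the critical points is invariant under $\operatorname{Aut}(\overline K/K)$, and so lies in the perfect closure of $K$. By (H1), it defines a class in $H(K)$.

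**Theorem 2.2.1.** *Let $\Lambda$ be simple, and let $F\in H^0(\Lambda(N))$ and $G\in H^0(\Lambda(N'))$ be separable. Then*
$$\Phi(F)+\Phi(G)\equiv N+N'+\sum_\beta w_\beta(F,G),$$
*where $\beta$ runs over the critical points of $\Lambda$.*

*Proof.* By (H1), we may assume that $K$ is infinite and perfect. Choose $N_0>N,N'$ such that $\Lambda(N_0)$ is globally generated, and let $J$ be a general section of $\Lambda(N_0)$. We prove the formula for the pair $(F,J)$. The same argument applies to $(G,J)$, and the theorem follows by addition.

By Lemma 2.1.2, $J$ is separable. Every fibre of $\Lambda$ contains an element of order $0$, so $J$ has no zero in common with $F$. Since $F$ is non-zero in every fibre, there is an exact sequence
$$0\to\mathcal O(N_0-N)\xrightarrow{\,F\,}\Lambda(N_0)\xrightarrow{\,F\wedge\,}\mathcal O(\lambda+N+N_0)\to0,$$
which remains exact on global sections. Hence $F\wedge J$ has simple zeros on $\mathbb P^1_v$, none of them below a critical point.

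Put $r=N_0-N$ and $h=\prod_{i=1}^r(v+\xi_i^4)$, with general $\xi_i\in K$. Consider the pencil
$$F_t=hF+tJ.$$
Its members have no common zero. So $\Phi(F_t)\in H(K(t))$ is the class of the cover $\varphi=hF/J:\mathbb P^1_x\to\mathbb P^1_t$. We have
$$\operatorname{Wr}(hF,J)=\Delta(v)\,W(u),\qquad \Delta=h\cdot(F\wedge J),$$
where $\Delta$ has simple zeros in $v$, away from the critical points. Thus $\varphi$ has two kinds of ramification points.

*(a) A point $\xi$ above a zero of $\Delta$.* Some member $F_{t_0}$ vanishes in the fibre at $\xi$. We can write $F_{t_0}=\delta^4J_1$, where $J_1,J$ is a local basis of $\Lambda(N_0)$. Also $J(\xi)\ne0$, as the pencil has no common zero. Since $\xi$ is not critical, $J_1/J$ has non-zero derivative at $\xi$. Therefore
$$\varphi+t_0=c\,\delta^4+c'\delta^5+\cdots,\qquad c'\neq0.$$
By Lemma 1.2.1, (i) or (iii), the contribution of $\xi$ to $\Phi(F_t)$ is unramified.

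*(b) A critical point $\beta$.* Here $hF,J$ is a basis of the fibre. Put $t_\beta=\varphi(\beta)$, which is neither $0$ nor $\infty$. We may take $\psi=J$ and $\chi=F_{t_\beta}$ in (2), so that $\varphi+t_\beta=a\delta^2+b\delta^3+\cdots$. By Lemma 1.2.1 (ii), the contribution of $\beta$ is, up to an unramified class,
$$\frac{a^3}{b^2(t+t_\beta)}=w_\beta(F_t,J).$$

It follows that $\Phi(F_t)+\sum_\beta w_\beta(F_t,J)$ is geometrically unramified on $\mathbb P^1_t$. By (H3), it is a constant $\gamma\in H(K)$.

At $t=\infty$ we find $\gamma\equiv\Phi(J)$. Over $K((t))$, the cover splits into an unramified part, given by the zeros of $F$, and $r$ quartic extensions, given by the points $\xi_i$. Since $F(\xi_i)\ne0$, each quartic extension has class $1$ by Lemma 1.2.1 (iii). By (H2),
$$\gamma\equiv\Phi(F)+r+\sum_\beta w_\beta(F,J).$$
This is the formula for $(F,J)$. $\square$

### 2.3 A flow on polynomials

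For $F=A(u)+xB(u)$ and a scalar $t$, put
$$F^t=A(u+t)+xB(u+t).$$
This linear operation preserves degrees and leading coefficients, and $(F^t)^{t'}=F^{t+t'}$. It preserves separability of polynomials, which means $\gcd(A,B)=1$. Moreover,
$$(h(v)F)^t=h(v+t^2)F^t.$$
So the flow carries a subbundle $\Lambda\subset\mathcal E_n$ to a subbundle $\Lambda^t$ of the same splitting type, with Wronskian $W(u+t)$.

**Proposition 2.3.1.** *Let $F\in K[x]$ be a separable polynomial with $F'\in K[x^4]$, and let $t$ be an indeterminate. There is a unique $c(F)\in K$ such that*
$$\Phi(F^t)\equiv c(F)\,t+\gamma\quad\text{in } H(K(t))$$
*for some $\gamma\in K$. Moreover, $c(F^\tau)=c(F)$ for every $\tau$ in an extension of $K$.*

*Proof.* We may assume that $d=\deg F\ge2$. Put $\sigma^2=t$. The substitution $x\mapsto x+\sigma$ turns $F^t$ into
$$P=F+\sigma F'.$$
Since $P'=F'$, the polynomial $P$ is separable of degree $d$ for every value of $\sigma$. Hence $\operatorname{Berl}(P)\in K[\sigma]$. We claim that its degree in $\sigma$ is at most $2$.

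Fix an absolute value on $\overline{K(\sigma)}$ which is trivial on $K$, with $|\sigma|>1$. Let $\xi$ and $\xi+\epsilon$ be distinct roots of $P$. Denote the Hasse derivatives by $D_j$. Then
$$F(\xi)=\sigma F'(\xi),\qquad F'(\xi)=\sum_{j\ge2}\big(D_jF(\xi)+\sigma D_jF'(\xi)\big)\epsilon^{j-1}.\tag{3}$$
By hypothesis, $D_2F'=D_3F'=0$.

Suppose first that $|\xi|\le1$. As $F$ and $F'$ are coprime, $\max(|F(\xi)|,|F'(\xi)|)=1$. Thus $|F'(\xi)|=|\sigma|^{-1}$. The terms of the sum in (3) are bounded by $|\epsilon|^{j-1}$ for $j=2,3$, and by $|\sigma||\epsilon|^{j-1}$ for $j\ge4$. This forces $|\epsilon|\ge|\sigma|^{-1}$.

Suppose next that $|\xi|=R>1$. Then $|F'(\xi)|=R^d/|\sigma|$. Every $g\in K[x]$ satisfies $|D_jg(\xi)|\le|g(\xi)|R^{-j}$. So the $j$-th term in (3) is bounded by $R^{d-j}|\epsilon|^{j-1}$. This forces $|\epsilon|\ge R/|\sigma|$.

In both cases $|\xi/\epsilon|\le|\sigma|$. By symmetry, $|(\xi+\epsilon)/\epsilon|\le|\sigma|$. Hence every term of $\operatorname{Berl}(P)$ is bounded by $|\sigma|^2$, which proves the claim.

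We can therefore write
$$\Phi(F^t)\equiv c_2\sigma^2+c_1\sigma+c_0\equiv(c_2+c_1^2)\,t+c_0,\qquad c_i\in K.$$
This holds over $K(\sigma)$, and so over $K(t)$ by (H1). The coefficient of $t$ is unique, because a polynomial of degree one has non-trivial class. The last assertion follows from uniqueness and from $(F^\tau)^t=F^{t+\tau}$. $\square$

## §3. The Generic Bundle

### 3.1 Construction

Fix the ground field $k$ and an integer $m\ge1$. Let $n=3m+1$ or $n=3m-1$, and put
$$(\lambda_1,\lambda_2)=\begin{cases}(\lceil m/2\rceil,\ \lfloor m/2\rfloor)&\text{if } n=3m+1,\\ (\lfloor (m-1)/2\rfloor,\ \lfloor m/2\rfloor)&\text{if } n=3m-1.\end{cases}$$
Then $\lambda=\lambda_1+\lambda_2$ equals $m$, respectively $m-1$. In both cases $n-1-2\lambda=m$.

A map $\mathcal O(\lambda_1)\oplus\mathcal O(\lambda_2)\to\mathcal E_n$ is a pair
$$(\psi_1,\psi_2)\in V_{n-4\lambda_1}\times V_{n-4\lambda_2}.$$
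The pairs which define a subbundle $\Lambda$ form an open set, which is non-empty by the example below. Such a $\Lambda$ is globally generated, so it is determined by the subspace $H^0(\Lambda)\subset V_n$. We write $k(\Lambda)$ for the field of definition of this subspace.

Let $\mathcal R$ be the closure of the set of these subspaces in the Grassmannian. It is irreducible. Since $|\lambda_1-\lambda_2|\le1$, the automorphism group of $\mathcal O(\lambda_1)\oplus\mathcal O(\lambda_2)$ has dimension $4$. Hence
$$\dim\mathcal R=(2n+2-4\lambda)-4=2m.$$
The *generic bundle* is the one corresponding to the generic point of $\mathcal R$.

**Proposition 3.1.1.** *The generic bundle $\Lambda$ has the following properties.*

*(i) It is simple, and neither $0$ nor $\infty$ is critical.*

*(ii) The quotient $\mathcal E_n/\Lambda$ is $\mathcal O(m-1)^2$ if $n=3m+1$, and $\mathcal O(m-1)\oplus\mathcal O(m-2)$ if $n=3m-1$.*

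*(iii) If $n=3m+1$, then $D_3\chi(\beta)\ne0$ at every critical point $\beta$, where $\chi$ is as in Definition 2.1.1.*

*Proof.* Properties (i) and (ii) are open, so one example over $\overline k$ suffices. Take
$$\psi_1=P(u),\qquad\psi_2=xQ(u),\qquad\deg P=m-\lambda_1,\quad\deg Q=\lambda_1,$$
with $PQ$ separable and $PQ(0)\ne0$. As a form of degree $n-4\lambda_i$, each $\psi_i$ vanishes to order at most $1$ at $\infty$, and at most $2$ elsewhere.

The even and the odd polynomials give a decomposition $\mathcal E_n=\mathcal E^+\oplus\mathcal E^-$. The summands have rank $2$, and degrees $\lfloor n/2\rfloor-1$ and $\lfloor(n-1)/2\rfloor-1$. The forms $\psi_1,\psi_2$ define line subbundles of degrees $\lambda_1,\lambda_2$ in $\mathcal E^+,\mathcal E^-$. The two quotients have the degrees stated in (ii).

The Wronskian is $PQ$, which is separable of degree exactly $m$. At each critical point, one of $\psi_1,\psi_2$ is a unit and the other has order exactly $2$. This gives (i).

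For (iii), note that a general $\psi_1$ is separable, and that $n-4\lambda_2\ge3$. Thus, for each finite $\beta$, the vector $(\psi_1,D_1\psi_1,D_3\psi_1)(\beta)$ is non-zero, while the corresponding vector for $\psi_2$ can be prescribed arbitrarily. Proportionality of the two vectors has codimension $2$ in the space of $\psi_2$. For a general $\psi_2$, it therefore occurs at no $\beta$. Since $\chi(\beta)=D_1\chi(\beta)=0$, this proves (iii). $\square$

### 3.2 Recovering the bundle from a section

**Proposition 3.2.1.** *Let $n=3m+1$, let $\Lambda$ be the generic bundle, and put $K=k(\Lambda)$. Let $f$ be the generic point over $K$ of $\mathbb P(H^0(\Lambda))$, respectively of the hyperplane of forms vanishing at $\infty$. Then $f$ is a separable form of degree $n$, and $K\subset k(f)$. Moreover, $f$ is generic of degree $3m+1$, respectively $3m$.*

*Proof.* In the first case, separability follows from Lemma 2.1.2, since $\Lambda$ is globally generated.

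In the second case, extend scalars and take a general pair $(\psi_1,\psi_2)$ defining $\Lambda$. Since $\lambda_1\ge1$, the hyperplane contains $\psi_1$. It also contains $\psi_2+cv^{\lambda_1}\psi_1$ for some scalar $c$. So it generates $\Lambda$ away from $\infty$. By global generation, it contains a section which is non-zero in the fibre at $\infty$. As $\infty$ is not critical, Lemma 2.1.2 applies again.

The bundle $\mathcal E_n/\mathcal Of$ is an extension of $\mathcal O(m-1)^2$ by $\Lambda/\mathcal Of\simeq\mathcal O(m)$. Hence $\operatorname{Hom}(\mathcal O(m),\mathcal E_n/\mathcal Of)$ has dimension $1$, and it determines $\Lambda$. This space commutes with field extensions, so $\Lambda$ is defined over $k(f)$.

Finally, $h^0(\Lambda)=m+2$. So $k(f)$ has transcendence degree $2m+(m+1)$, respectively $2m+m$. $\square$

**Proposition 3.2.2.** *Let $f$ be generic of degree $n=3m-1$. There is a unique rank two subbundle $\Lambda\subset\mathcal E_n$ of degree $m-1$ which has $f$ as a section and $\infty$ as a critical point. It is defined over $k(f)$, belongs to $\mathcal R$, and is simple.*

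*Proof.* Start with the generic bundle $\Lambda_0$ and its generic section $f$, which is separable. By Proposition 3.1.1 (ii),
$$\mathcal E_n/\mathcal Of\simeq\mathcal O(m-1)^2\oplus\mathcal O(m-2).$$
So $T=\operatorname{Hom}(\mathcal O(m-1),\mathcal E_n/\mathcal Of)$ has dimension $2$. The line $\mathbb P(T)$ is defined over $k(f)$, and parametrises the subbundles of degree $m-1$ containing $f$. The pair $(\Lambda_0,f)$ has transcendence degree $2m+m=n+1$. Hence $f$ is generic, and $\Lambda_0$ is the generic point of $\mathbb P(T)$.

The Wronskian $W_g=\operatorname{Wr}(f,g)$ is linear in $g\in T$. We claim that $W_g\ne0$ for $g\ne0$. Otherwise, each section $G$ of the corresponding bundle satisfies $(G/f)'=0$, so the poles of $G/f$ have even order. They are at most simple, so $G/f$ is constant. This is impossible, as the space of sections has dimension $m+1\ge2$.

Now let $\beta$ be transcendental over $k(f)$. By the claim, the ratio of the Wronskians of two basis vectors of $T$ is a non-constant function. Therefore exactly one point $[g]\in\mathbb P(T)$ has $\beta$ as a critical point, and $[g]$ is transcendental over $k(f)$. Its bundle is thus simple and of type $(\lambda_1,\lambda_2)$.

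The substitution $x\mapsto\beta+1/x$ moves this critical point to $\infty$, and turns $f$ into another generic form. This proves existence and uniqueness after a field extension. The bundle is given by the kernel of the linear form $g\mapsto W_g(\infty)$, so it is defined over $k(f)$. $\square$

## §4. Linearising the Discriminant

Every $n\ge2$ is of the form $3m-1$, $3m$ or $3m+1$, with $m\ge1$. We prove $(\mathrm L_n)$ in each case. We use twice that a rank two bundle of degree $0$ on $\mathbb P^1$ with a nowhere vanishing section is trivial.

### 4.1 The case of a rational critical point

**Proposition 4.1.1.** *Assertion $(\mathrm L_n)$ holds for $n=3m-1$.*

*Proof.* Let $f$ and $\Lambda$ be as in Proposition 3.2.2. Let $\Lambda^\flat\subset\Lambda$ be the subsheaf of sections which are proportional to $f$ in the fibres at the $m-1$ finite critical points. These points have an étale image in $\mathbb P^1_v$, so $\Lambda^\flat$ is defined over $k(f)$. It has degree $0$, and $f$ is a nowhere vanishing section. Hence $\Lambda^\flat\simeq\mathcal O^2$, and $H^0(\Lambda^\flat)$ maps isomorphically onto the fibre of $\Lambda$ at $\infty$.

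Let $M\subset k(f)$ be the field of definition of $\Lambda$ and of the subspace $H^0(\Lambda^\flat)$. The bundle $\Lambda$ is not generic in $\mathcal R$, because $\infty$ is critical. The subsheaf $\Lambda^\flat$ depends on $m-1$ points of projective lines. So
$$\operatorname{trdeg}_kM\le(2m-1)+(m-1)=n-1.$$

Choose a basis $\psi,\chi$ of $H^0(\Lambda^\flat)$ over $M$, with $\chi(\infty)=0$. Up to a scalar, $f=\psi+\eta\chi$, and then $k(f)=M(\eta)$. It follows that $\eta$ is transcendental over $M$, and that $M$ has transcendence degree $n-1\ge1$. In particular $M$ is infinite. After adding an $M$-multiple of $\chi$ to $\psi$, we may assume that $\psi$ is separable.

Apply Theorem 2.2.1 to $f$ and $\psi$. They are proportional at the finite critical points, so only $\infty$ contributes:
$$\Phi(f)\equiv\operatorname{Berl}(\psi)+\frac{a^3}{b^2}\,\eta .$$
Here $a,b$ are as in (2), with $\delta=1/x$, and they lie in $M^\times$. Take $t$ to be the right-hand side. $\square$

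### 4.2 The remaining cases

**Proposition 4.2.1.** *Assertions $(\mathrm L_{3m})$ and $(\mathrm L_{3m+1})$ hold.*

*Proof.* Let $n=3m+1$, and let $\Lambda$, $K$ and $f$ be as in either case of Proposition 3.2.1. Put
$$Z=K[u]/(W).$$
This is an étale algebra of degree $m$, in which $u$ is invertible. It is also generated by $v=u^2$, so $\operatorname{Spec}Z$ is a closed subscheme of $\mathbb P^1_v$. We write $\operatorname{Tr}$ for the trace of $Z$ and of its scalar extensions.

*Step 1. A reference polynomial.* The map $D_3:A+xB\mapsto\dot B$ is a $K(v)$-linear form on $K(x)$. By Proposition 3.1.1 (iii), it is non-zero on $\Lambda$. Its kernel in $\Lambda$ is therefore a line subbundle $\mathcal O(-N)$. Let $F_*\in H^0(\Lambda(N))$ be its monic generator. Then $F_*'\in K[x^4]$.

The section $F_*$ is non-zero in every fibre. By Proposition 3.1.1 (iii), it is not proportional to $\chi$ at any critical point. So $F_*$ is separable, by Lemma 2.1.2.

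*Step 2. The discriminant in coordinates.* Let $\beta$ be a critical point, and $u_\beta=\beta^2$. Over $K(u_\beta)$, choose a local basis
$$\psi=A+xB,\qquad\chi=C+xD,\qquad C(u_\beta)=D(u_\beta)=0,$$
of $\Lambda$. Evaluating at $u_\beta$, put
$$\omega=A\dot D+B\dot C,\qquad\rho=A\dot C/\omega,\qquad\theta=B\dot D/\omega .$$
Here $\omega\ne0$, since it is the derivative of the Wronskian with respect to $u$. The values $\rho$ and $\theta$ do not depend on the basis, so they define elements $\rho,\theta\in Z$. This definition only requires that $W$ be separable of degree $m$.

With $\delta=x+\beta$, we have
$$\chi=(\dot C+\beta\dot D)\delta^2+\dot D\delta^3\pmod{\delta^4},\qquad\psi=(A+\beta B)+B\delta\pmod{\delta^2}.$$
Thus $a=(\dot C+\beta\dot D)/(A+\beta B)$ and $b=\omega/(A+\beta B)^2$ in (2). Consequently
$$\frac ab=\rho+\theta u_\beta+\beta,\qquad\frac{a^2}b=\frac{\dot C^2+u_\beta\dot D^2}\omega\in K(u_\beta)^\times .$$

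Now take $\psi=F_*$. Write $f=s\psi+s'\chi$ in the fibre at $\beta$, and put
$$z_\beta=\frac{a^2}b\cdot\frac{s'}s .$$
This does not depend on the scaling of $f$ or $\chi$. So the $z_\beta$ define an element $z\in Z\otimes_Kk(f)$, and
$$w_\beta(f,F_*)=(\rho+\theta u_\beta+\beta)\,z_\beta .$$
Since $\big(\sum_\beta\beta z_\beta\big)^2=\operatorname{Tr}(uz^2)$, Theorem 2.2.1 gives
$$\Phi(f)\equiv\Phi(F_*)+N+\operatorname{Tr}(\rho z+\theta uz+uz^2).\tag{4}$$

*Step 3. The coordinates of $z$ are independent.* Let $L\subset k(f)$ be generated over $K$ by the $m$ coordinates of $z$. The element $z$ determines the lines spanned by $f$ in the fibres of $\Lambda$ along $\operatorname{Spec}Z$. The subsheaf $\Lambda^\flat\subset\Lambda$ of sections lying in these lines is defined over $L$. It has degree $0$, and $f$ is a nowhere vanishing section, so $\Lambda^\flat\simeq\mathcal O^2$.

In degree $3m+1$, the form $f$ lies on the line $\mathbb P(H^0(\Lambda^\flat))$. Hence $k(f)=L(\eta)$ for a coordinate $\eta$ on this line.

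In degree $3m$, note that $\Lambda^\flat=\Lambda$ near $\infty$, so its sections do not all vanish at $\infty$. Hence $f$ is the unique point of the line which does, and $k(f)=L$.

By Proposition 3.2.1, the coordinates of $z$, together with $\eta$ in the first case, are algebraically independent over $K$. In particular, $L$ has transcendence degree $3m$ over $k$.

The right-hand side of (4) lies in $H(L)$. It suffices to write $L=M(t)$, with $t$ transcendental over $M$ and representing this class. In degree $3m+1$ we then replace $M$ by $M(\eta)$.

*Step 4. Moving the bundle.* Put
$$\tau=\frac{\operatorname{Tr}(uz)}{\operatorname{Tr}(z)}\in L,\qquad\widetilde\Lambda=\Lambda^\tau .$$
The Wronskian of $\widetilde\Lambda$ is $W(u+\tau)$. Its étale algebra is identified over $L$ with $Z\otimes_KL$, the new generator being $\tilde u=u+\tau$. Under this identification, the elements $\rho,\theta$ of $\widetilde\Lambda$ agree with those of $\Lambda$. Indeed, they are built from values and derivatives of $A,B,C,D$, which the flow only translates.

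Let $M\subset L$ be generated over $k(\widetilde\Lambda)$ by the coordinates of $z$ in the basis $1,\tilde u,\dots,\tilde u^{m-1}$. Since $\Lambda=\widetilde\Lambda^{\,\tau}$, we have $L=M(\tau)$.

We claim that $\tau$ is transcendental over $M$. If not, $M$ has transcendence degree $3m$. As $\widetilde\Lambda\in\mathcal R$ and $\dim\mathcal R=2m$, the bundle $\widetilde\Lambda$ is then generic, and the new coordinates of $z$ are algebraically independent over $k(\widetilde\Lambda)$. By Proposition 3.1.1 (i), $\tilde u$ is invertible, so $\operatorname{Tr}(\tilde uz)\ne0$. But the definition of $\tau$ gives $\operatorname{Tr}(\tilde uz)=0$. This proves the claim.

*Step 5. Linearity.* The flow preserves the condition $F'\in K[x^4]$, over any field of coefficients. So $G=F_*^\tau$ is the monic polynomial of least degree which lies in the generic fibre of $\widetilde\Lambda$ and satisfies this condition. Hence $G$ has coefficients in $k(\widetilde\Lambda)\subset M$. It is separable, and $F_*=G^\tau$.

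Apply Proposition 2.3.1 to $G$ over $M$, with $\tau$ as the indeterminate. We obtain
$$\Phi(F_*)\equiv c\,\tau+\gamma_0,\qquad\gamma_0\in M,\qquad c=c(G)=c(F_*)\in M\cap K.$$
Substituting this and $u=\tilde u+\tau$ in (4) gives
$$\Phi(f)\equiv\ell\,\tau+\gamma,$$
where
$$\ell=c+\operatorname{Tr}(\theta z)+\operatorname{Tr}(z)^2,\qquad\gamma=\gamma_0+N+\operatorname{Tr}(\rho z+\theta\tilde uz+\tilde uz^2).$$

Both $\ell$ and $\gamma$ lie in $M$, because the traces can be computed from $\widetilde\Lambda$ and $z$. Moreover, $\ell$ is a polynomial over $K$ in the independent coordinates of $z$, with non-zero quadratic part $\operatorname{Tr}(z)^2$. So $\ell\ne0$. The element $t=\ell\tau+\gamma$ satisfies $L=M(t)$, as required. $\square$

Propositions 4.1.1 and 4.2.1 prove Theorem B, and hence Theorem A.

### 4.3 Generic polynomials and the Grunwald problem

*Proof of Theorem C.* Let $V$ be the permutation representation of $A_n$ over $\mathbb F_2$. By Theorem A, there is a dense invariant open subset $\widetilde U\subset V$, on which the $x_i$ are pairwise distinct, such that $U=\widetilde U/A_n$ is isomorphic to an open subset of $\mathbb A^n$. The map $\widetilde U\to U$ is an $A_n$-torsor.

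Let $T$ be an $A_n$-torsor over an infinite field $K$. By Hilbert's Theorem 90, the twist of $V$ by $T$ is a vector space. Hence the twist of $\widetilde U$ has a $K$-point. This means that $T$ is the fibre of $\widetilde U\to U$ over a point of $U(K)$. So $\prod_i(X+x_i)$, with its coefficients expressed in the coordinates of $U$, is a generic polynomial. This proves (i).

For (ii), enlarge $S$ by one new place for each conjugacy class of $A_n$. At that place, prescribe the unramified torsor with Frobenius in the given class. Each prescribed torsor is the fibre over a point of $U(K_w)$. By Krasner's lemma, it is also the fibre over all nearby points.

Weak approximation in $\mathbb A^n$ now gives a point of $U(K)$ whose fibre induces all the prescribed torsors. The Galois group of this fibre meets every conjugacy class of $A_n$. By Jordan's lemma, it equals $A_n$. $\square$
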